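\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\bO}{\mathbf O}
\newcommand{\cG}{\mathcal G}
\newcommand{\dH}{\dim_{\mathcal H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Prescribed Hausdorff dimensions]{Prescribed and non-computable Hausdorff dimensions for integral Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which numbers greater than $2$ are critical exponents of finitely generated M\"obius groups with integer matrices. They are exactly the limits of computable increasing sequences of rationals. Each of them is also the Hausdorff dimension of the limit set of a Zariski dense group of this kind. Already in $\R^3$ there is such a group for which no algorithm can approximate the dimension of the limit set to arbitrary accuracy.
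\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The formulas of Bowen and Sullivan express the Hausdorff dimension of a conformal fractal as the zero of a pressure function or as a critical exponent. For nonlinear fractals they almost never give a closed form, and much work has gone into evaluating them numerically. McMullen \cite{McM} gave an algorithm for Kleinian groups and Julia sets. Falk and Nussbaum \cite{FN} obtained rigorous enclosures for continued fractions, and Vytnova and Wormell \cite{VW} certified $128$ digits for the Apollonian gasket. Chousionis, Leykekhman, Urba\'nski and Wendt \cite{CLUW} built a method for conformal graph directed Markov systems in $\R^n$ and applied it, among other examples, to Schottky-type groups in $\R^3$; see also \cite{BCLU}.

Two questions lie behind this work. Can the dimension be computed for every conformal fractal that is described by finitely many integers? And what kind of numbers are these dimensions? We study both for finitely generated subgroups $H$ of $\bO_n=\mathrm O^+(n+1,1;\Z)$, which acts on $\R^n\cup\{\infty\}$ by M\"obius maps. We write $\Lambda(H)$ for the limit set and $\delta(H)$ for the critical exponent.

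A real number is \emph{computable} if an algorithm approximates it to any requested accuracy. It is \emph{lower semicomputable} if it is the limit of a computable increasing sequence of rationals.

\begin{thm}\label{thm:main}
For a real number $s>2$ the following are equivalent.
\begin{enumerate}
\item $s$ is lower semicomputable.
\item $s=\delta(H)$ for some $n$ and some finitely generated $H<\bO_n$.
\item For every $n>2s+3$ there is a finitely generated Zariski dense $H<\bO_n$ with
\[
\dH\Lambda(H)=\delta(H)=s .
\]
\end{enumerate}
\end{thm}

For example, $\bO_{10}$ has finitely generated thin subgroups whose limit sets have dimension exactly $5/2$, $\sqrt5$, $e$, $\pi$, and $2$ plus Chaitin's halting probability. As far as we know, no finitely generated subgroup of any $\bO_n$ was previously known to have an irrational exponent or dimension. Non-computability appears as soon as $n=3$.

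\begin{thm}\label{thm:three}
For every $\varepsilon>0$ there is a finitely generated Zariski dense $H<\bO_3$ for which $\dH\Lambda(H)=\delta(H)$ is a non-computable number in $(2,2+\varepsilon)$.
\end{thm}

Thus no method of arbitrarily precise rigorous estimates can cover all finitely generated Kleinian groups in $\R^3$. Our groups are geometrically infinite and have non-maximal dimension. In the plane this combination is impossible, by a theorem of Bishop and Jones \cite{BJ}.

The closest realization results use infinitely many generators. They include the solution of the Texan conjecture by Kesseb\"ohmer and Zhu \cite{KZ} and the work of Coulon, Louvaris, Wise and Yehuda \cite{CLWY} on growth spectra, which for finitely generated subgroups gives a dense set of values. Theorem \ref{thm:main} is an analogue of the Hochman--Meyerovitch description of the entropies of multidimensional shifts of finite type \cite{HM}. The last step in the proof of Theorem \ref{thm:three} plays strict monotonicity against undecidability, as Bodart and Osin \cite{BO} did for spectral radii of finitely presented groups.

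Our construction starts from a fibered hyperbolic $3$-manifold, whose infinite cyclic cover stores an integer. When two such covers are joined along a cusp at different speeds, this integer is multiplied by a rational number. The same mismatch underlies the non-separable subgroups of Rubinstein and Wang \cite{RW} and of Sun \cite{Sun}. By the coding of Minsky \cite{Min} and Conway \cite{Con}, these multiplications can simulate any program. A commuting letter, used as in Higman's embedding theorem \cite{Hig}, then lets finitely many generators produce any computably enumerable colored graph. The main task is to control the dimension exactly, although the machinery itself contributes to it. We do so with a family of transfer matrices whose pressure can be adjusted in arbitrarily small steps and certified from both sides.

We do not determine the set of exponents for a fixed $n$, or the exponents below $2$. The necessary condition in Theorem \ref{thm:main} concerns $\delta(H)$, and we do not claim it for $\dH\Lambda(H)$ when the two differ.

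Sections \ref{sec:group} and \ref{sec:machine} contain the basic construction, and Theorem \ref{thm:three} is proved in Section \ref{sec:three}. The transfer matrices are studied in Section \ref{sec:pressure}, and Theorem \ref{thm:main} is proved in Section \ref{sec:final}.

\section{Preliminaries}

\subsection{Kleinian groups}
Let $\ip xy=x_1y_1+\dots+x_{n+1}y_{n+1}-x_0y_0$. The group $\bO_n$ consists of the integer matrices preserving this form and the upper sheet $\Hy^{n+1}$ of the hyperboloid. We regard $\bO_3$ as a subgroup of $\bO_n$ for $n\ge3$. We fix $o\in\Hy^{n+1}$ with algebraic coordinates and put $\ell(\gamma)=d(o,\gamma o)$. Then $\delta(H)$ is the abscissa of convergence of the Poincar\'e series $\sum_{\gamma\in H}e^{-t\ell(\gamma)}$. We use the following facts about a non-elementary discrete group $H$.

\begin{enumerate}
\item[(K1)] $\delta(H)\le\dH\Lambda(H)$ \cite{BJ}, and $\#\{\gamma\in H:\ell(\gamma)\le R\}\le Ce^{\delta(H)R}$ for all $R$ \cite{S79}.
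\item[(K2)] If $H$ has a finite-sided Dirichlet domain, it is geometrically finite \cite{Bow}. In that case $\delta(H)=\dH\Lambda(H)$ and the Poincar\'e series diverges at $\delta(H)$ \cite{S84}. Moreover, the stabilizer of a parabolic point $\xi$ acts cocompactly on $\Lambda(H)\setminus\{\xi\}$.
\item[(K3)] Let $n/2<t<n$. If a positive, locally Lipschitz, $H$-invariant function $u$ satisfies $\nabla^2u+t(n-t)u\le0$ in the sense of distributions, then $\delta(H)\le t$ \cite{S87}.
\end{enumerate}

The group $H$ is Zariski dense, in the sense that its Zariski closure contains $\mathrm{SO}(n+1,1)$, if $\Lambda(H)$ lies in no round hypersphere.

\subsection{Semicomputability}
We abbreviate ``computably enumerable'' to c.e. An algorithm may have finitely many constants and matrices built in, so these need not be found effectively.

\begin{lem}\label{lem:nec}
If $H<\bO_n$ is finitely generated, then $\delta(H)$ is lower semicomputable.
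\end{lem}

\begin{proof}
Elementary groups have rational exponents. Otherwise let $N(R)$ count the $\gamma\in H$ with $\ell(\gamma)<R$. By (K1) there is an integer $C$ such that
\[
\delta(H)=\sup_{R\in\N}\frac{\log N(R)-\log C}{R}.
\]
Listing the products of the generators approximates each $N(R)$ from below.
\end{proof}

\subsection{Gluing group actions}
Groups act on abstract sets from the right. Let $A$ be obtained from a group $A_0$ by amalgamating groups $A_1,\dots,A_m$ along subgroups $E_i=A_0\cap A_i$. Every element of $A$ is given by a \emph{reduced word} $a_0b_1a_1\cdots b_ka_k$. Here $a_l\in A_0$, $b_l\in A_{i_l}\setminus E_{i_l}$, and $a_l\notin E_{i_l}$ whenever $i_l=i_{l+1}$. The next lemma is a form of the covering theory of graphs of groups \cite{Bass}.

\begin{lem}\label{lem:glue}
Let $X$ be an $A_0$-set and $Y_i$ an $A_i$-set, with the sets $Y_i\setminus X$ disjoint. Suppose that the two actions of $E_i$ preserve $X\cap Y_i$ and agree on it. Then all these actions extend to an $A$-set $\widetilde X$ with the following properties.
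\begin{enumerate}
\item If a reduced word takes a point of $X$ to a point of $X$, then along the way each $b_l$ takes a point of $X\cap Y_{i_l}$ to a point of $X\cap Y_{i_l}$.
\item If each $X\cap Y_i$ has finitely many $E_i$-orbits, and all stabilizers in $X$ and in the $Y_i$ are finitely generated, then so are all stabilizers in $\widetilde X$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose an $E_i$-orbit $O$ lies in an $A_0$-orbit but not yet in an $A_i$-orbit. Attach the induced set $O\times_{E_i}A_i$ along $O$. Do the same with $A_0$ and $A_i$ interchanged, and iterate. Every factor acts on the union, so $A$ does.

An element outside $E_i$ moves $O$ off itself inside the induced set. Hence a reduced word that enters a new piece continues into newer pieces and never returns, which gives (1). A stabilizer is the fundamental group of the graph of groups formed by the orbits of the factors. The new pieces form hanging trees, in which each vertex group equals the group of the edge leading to it. Collapsing these trees leaves a finite graph with finitely generated vertex groups, which gives (2).
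\end{proof}

\section{A geometrically finite group of dimension close to two}\label{sec:group}

We work in $\Hy^4$, with coordinates $(x_1,x_2,x_3,x_4;x_0)$. For an integer $d\ge2$ put
\begin{gather*}
\rho_1=(0,1,d,0;d),\qquad \rho_2=(0,-d,1,0;d),\\
\rho_3=(0,-1,-d,0;d),\qquad \rho_4=(0,d,-1,0;d),\\
r=(0,0,0,1;0),\qquad \pi=(\alpha,0,0,-\mu;1/d).
\end{gather*}
Here $\alpha,\mu\in\Q$ satisfy $\alpha^2+\mu^2=1+d^{-2}$ and $\mu>1$. Such numbers exist because this circle has a rational point. All six vectors have norm $1$, and
\[
\ip r{\rho_i}=0,\quad \ip\pi{\rho_i}=-1,\quad \ip\pi r=-\mu,\quad
\ip{\rho_i}{\rho_j}\in\{-d^2,-2d^2-1\}\ \ (i\ne j).
\]
The reflections in $r$ and $\rho_i$ belong to $\bO_3$, and we denote them by the same letters. The vectors $p_i=\rho_i+\pi$ are null and $\nu=r+\mu\pi$ is timelike. All of them are future directed and orthogonal to $\pi$.

The stabilizer $G_0$ of $\pi$ in $\bO_3$ is a non-uniform arithmetic lattice on $\Pi=\pi^\perp\cap\Hy^4$. Since $r$ and $\pi$ span a Lorentzian plane, only finitely many integer vectors $v$ of norm $1$ satisfy $\ip vr=0$ and $\ip v\pi=-1$. Fix $q>2d^2+2$ so that they are distinct modulo $q$. We call a finite index subgroup $G<G_0$ \emph{admissible} if it is trivial modulo $q$. It is then torsion free, and the stabilizer $P_i$ of $p_i$ in $G$ is a rank two group of parabolic translations. Put
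\[
P=P_4,\qquad W=\langle\rho_1,\rho_2,\rho_3\rangle,\qquad
\Delta_0=\langle G,W\rangle,\qquad \Delta=\langle\Delta_0,r\rangle .
\]

\begin{lem}\label{lem:structure}
Let $G$ be admissible. Then $\Delta_0$ is obtained from $G$ by amalgamating $P_i\times\langle\rho_i\rangle$ along $P_i$ for $i=1,2,3$, and
\[
\Delta=\Delta_0*_W(W\times\langle r\rangle).
\]
The group $\Delta$ has a finite-sided Dirichlet domain, and the stabilizer of $p_4$ in $\Delta$ is $P$.
\end{lem}

\begin{proof}
For $g\in G$ we have
\begin{gather*}
\ip{g\rho_i}{\rho_j}=1+\ip{gp_i}{p_j}\le1,\qquad
\ip{gr}{r}=\mu^2+\ip{g\nu}\nu\le1,\\
\ip{r}{g\rho_i}=\mu+\ip\nu{gp_i}<2 .
\end{gather*}
Each of these integers is congruent modulo $q$ to its value at $g=1$. Hence each is at most $-d^2$, with three exceptions. The first equals $1$ when $i=j$ and $g\in P_i$. The second equals $1$ when $g=1$. The third equals $0$ when $g\rho_i=\rho_i$, and only then, by the choice of $q$.

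Call the hyperplanes orthogonal to $gr,g\rho_1,g\rho_2,g\rho_3$, $g\in G$, \emph{walls}. The pairs $gr,g\rho_i$ are orthogonal, and any other two walls are at distance at least $\ell_0=\operatorname{arccosh}d^2$. The inequalities $\ip xv\le0$, over all these vectors $v$, define a right-angled polyhedron $\mathcal Q$ with $\Pi$ in its interior. The reflections in the walls therefore generate a right-angled Coxeter group $\mathcal R$ with chamber $\mathcal Q$ \cite{Vin}, and $\Delta=\mathcal R\rtimes G$. This gives the amalgam decompositions.

A Dirichlet domain of $\Delta$ centered on $\Pi$ is the part of $\mathcal Q$ that projects orthogonally to a Dirichlet domain $F\subset\Pi$ of $G$. The walls project to finitely many $G$-orbits of balls and of horoballs at cusps, and only finitely many of these meet $F$. So the domain is finite-sided.

Finally, $\ip{p_4}v<0$ for every wall vector $v$, whereas a nontrivial element of $\mathcal R$ moves $\overline{\mathcal Q}$ to the other side of some wall. Hence the stabilizer of $p_4$ lies in $G$.
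\end{proof}

\begin{lem}\label{lem:thin}
Let $0<\varepsilon<1$. If $d$ is large, then $2\le\delta(\Delta)\le2+\varepsilon$ for every admissible $G$.
\end{lem}

\begin{proof}
The lower bound holds because $\delta(G)=2$. Below, $C$ denotes absolute constants.

Let $x$ lie on a wall $m_0$. We claim that at most $Ce^{2R}$ walls disjoint from $m_0$ meet $B(x,R)$. Let $m$ be such a wall and $y$ its point nearest to $x$. Every wall comes within distance $1$ of $\Pi$, so choose such points $x'\in m_0$ and $y'\in m$. The segment $[x,y']$ passes within $C$ of $y$ and stays within $C$ of $[x,x']\cup[x',y']$. Since $d(y,m_0)\ge\ell_0$ is large, $y$ is within $C$ of $\Pi$. The points $y$ form the union of two $1$-separated sets, one for each kind of wall. The claim now follows from the volume growth of $\Pi$.

Let $f(\tau)=e^{-\varepsilon\tau}\cosh^{-2}\tau$, and for $x\in\mathcal Q$ let
\[
u(x)=\sum_{\text{walls }m}f(d(x,m)).
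\]
The claim, applied on the wall of $r$, shows that the series converges locally uniformly with its derivatives. Since
\[
f''+3\tanh\tau\,f'=(-2+\varepsilon^2+\varepsilon\tanh\tau)f\le-(2+\varepsilon)(1-\varepsilon)f,
\]
we have $\nabla^2u+(2+\varepsilon)(1-\varepsilon)u\le0$ inside $\mathcal Q$.

Consider the inward normal derivative of $u$ on a wall $m_0$. The wall itself contributes $-\varepsilon$, the orthogonal walls contribute $0$, and the others contribute at most $C\varepsilon^{-1}e^{-\varepsilon\ell_0}$. For large $d$ the total is negative. So the $\mathcal R$-invariant extension of $u$ satisfies the same inequality in the sense of distributions. It is $\Delta$-invariant, and (K3) applies.
\end{proof}

The lattice $G_0$ is commensurable with a Bianchi group, so it virtually fibers over the circle \cite{Agol}. Thus some finite index subgroup has a homomorphism $\psi$ to $\Z$ which has finitely generated kernel and is nonzero on every cusp group. The limit set of the kernel is $\partial\Pi$.

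\begin{lem}\label{lem:speed}
For each rational $\lambda>0$ there is a homomorphism $\psi^\lambda$ from a finite index subgroup of $G_0$ to $\Q$, with finitely generated kernel, which equals $\psi$ on the stabilizer of $p_1$ and $\lambda^{-2}\psi$ on the stabilizer of $p_2$.
\end{lem}

\begin{proof}
Let $h$ be the rational isometry with $hp_1=\lambda p_1$ and $hp_2=\lambda^{-1}p_2$ which fixes every vector orthogonal to $p_1$ and $p_2$. It commensurates $G_0$. Conjugation by $h$ multiplies translation vectors at $p_1$ by $\lambda$ and those at $p_2$ by $\lambda^{-1}$. Take $\psi^\lambda(g)=\lambda^{-1}\psi(hgh^{-1})$.
\end{proof}

\section{Counter machines}\label{sec:machine}

Fix a finite set $J$ of colors. A \emph{pattern} is a bipartite graph, with left and right vertices, whose edges are colored by $J$ so that each vertex has at most one edge of each color. A pattern on the vertex set $\{L,R\}\times\N$ is a set of triples $(a,b,j)\in\N\times\N\times J$. We call $a$ the \emph{index} of the vertices $(L,a)$ and $(R,a)$.

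Let $(\mathcal E_e)_{e\in\N}$ be the standard list of all c.e.\ sets of such triples. Let $\kappa(e,a)\ge a+2$ be a computable pairing function.

\subsection{Schemes}
A \emph{scheme} is a finite directed graph whose vertices are called \emph{states}. Each edge has a label $(\lambda^2,D)$, where $\lambda>0$ is rational, $D\subset\Z$ is periodic, and $\lambda^2D\subset\Z$. The \emph{configuration graph} has vertices $(u,x)$, where $u$ is a state and $x\in\Z$ is the \emph{position}. An edge $u\to u'$ of the scheme joins $(u,x)$ to $(u',\lambda^2x)$ for every $x\in D$. Components are taken in the undirected sense.

Let $b_0=4$, $b_1=9$, $b_2=25,\dots$ be the squares of the primes. A deterministic counter machine \cite{Min} with registers $1,2,\dots$ becomes a scheme when register $i$ is stored as the exponent of $b_i$. An increment has the label $(b_i,\Z)$. The two branches of a conditional decrement have the labels $(b_i^{-1},b_i\Z)$ and $(1,\Z\setminus b_i\Z)$.

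For $j\in J$ choose a machine $M_j$ with input $(\mathsf a,\mathsf b)$ in registers $1$ and $2$, whose start state is never re-entered, and which behaves as follows.
\begin{itemize}
\item It halts exactly when $\mathsf a=\kappa(e,a)!$ and $\mathsf b=\kappa(e,b)!$ for some $e$ and some $(a,b,j)\in\mathcal E_e$. Its final registers are then $(e,0,0,\dots)$.
\item Otherwise it passes infinitely often through a special state, in which its registers show the input and the number of earlier passages.
\end{itemize}
So non-halting runs never repeat a configuration, and those from different inputs never meet. Since each configuration has at most one successor, the component of any input is a tree. If the run does not halt, this tree contains no other input.

By \emph{bases} we mean $b_0$ and the finitely many $b_i$ used by these machines. Let $U$ be the set of integers divisible by no base other than $4$. Let $U'$ be the set of those divisible by no base other than $9$ and $25$. The \emph{left} and \emph{right schemes} of color $j$ are copies of $M_j$ with three more states $0,1,2$ and the following edges.
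\[
\begin{array}{c|cc}
&\text{left}&\text{right}\\ \hline
0\to1&(1,U)&(1,U)\\
1\to1&(9/4,\,4\Z)&(9,\Z)\\
1\to2&(1,\{x:4\nmid x,\ 25\nmid x\})&(1,\{x:25\nmid x\})\\
2\to2&(25,\Z)&(25/4,\,4\Z)\\
2\to\text{start}&(1,U')&(1,U')
\end{array}
\]

Suppose that $\mathcal E=\mathcal E_e$ is a pattern. The \emph{site} of a vertex $v$ of index $a$ is $x_v=(0,4^{\kappa(e,a)!})$, taken in the scheme on the side of $v$. The \emph{roots} $c_L,c_R$ are the two copies of $(\text{halt},9^e)$.

Within the three new states, the left component of $(0,4^{\mathsf a})$ and the right component of $(0,4^{\mathsf b})$ are the trees
\begin{equation}\label{eq:trees}
\begin{aligned}
&\{(0,4^{\mathsf a})\}\cup\{(1,4^{\mathsf a-i}9^i)\}_{0\le i\le\mathsf a}\cup\{(2,9^{\mathsf a}25^i)\}_{i\ge0},\\
&\{(0,4^{\mathsf b})\}\cup\{(1,4^{\mathsf b}9^i)\}_{i\ge0}\cup\{(2,4^{\mathsf b-l}9^i25^l)\}_{i\ge0,\ 0\le l\le\mathsf b}.
\end{aligned}
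\end{equation}
We write $T_v$ for the tree containing $x_v$.

\begin{lem}\label{lem:root}
The components of $c_L$ and $c_R$ are trees. Outside the states of $M_j$ they consist of the $T_v$ for which $v$ has an edge of color $j$. In the states of $M_j$ all their positions are odd. If $v,v'$ are joined by an edge of color $j$, then the paths from $x_v$ and $x_{v'}$ to the roots follow corresponding edges of the two schemes.
\end{lem}

\begin{proof}
The first tree in \eqref{eq:trees} is joined by one edge to each input $(\mathsf a,i)$, and the second to each input $(i,\mathsf b)$. Since $\mathcal E$ is a pattern, at most one input joined to $T_v$ halts. One does exactly when $v$ has an edge of color $j$, and its run ends at the root. The other inputs lie in disjoint trees that contain no further input. This gives the first three assertions.

For the last one, both paths take the loop at $1$ exactly $\mathsf a$ times and the loop at $2$ exactly $\mathsf b$ times. They then follow the run of $M_j$ on $(\mathsf a,\mathsf b)$.
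\end{proof}

\subsection{From schemes to actions}
We modify the left and right schemes in the same way. Replace the states other than $0$ by finite trees and subdivide the edges, giving every new edge the label $(1,\Z)$. We can arrange that there are no loops, and that each edge has a \emph{port} in $\{1,2,3\}$, with distinct ports at each state. We can also arrange that each original edge has port $2$ and starts at its own state of valence two, whose other edge has port $1$. We call that state a \emph{converter}. Contracting the new edges, which form finite trees, recovers the old configuration graph. So Lemma \ref{lem:root} still applies.

Put $\psi_u=\psi^\lambda$ if $u$ is the converter of an edge with label $(\lambda^2,D)$, and $\psi_u=\psi$ for all other states. Choose an admissible $G$ on which all these maps are defined, for all colors. After multiplying them by a common positive integer, we may assume that their values are integers and are periods of every set $D$.

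Let $X_j$ be the set of configurations of the two schemes of color $j$, with the action
\[
(u,x)g=(u,x+\psi_u(g)),\qquad g\in G .
\]
Its stabilizers are finitely generated. The configurations in the two states $0$ form a $G$-set $Z=\{L,R\}\times\Z$. It is the same for all colors, and it contains the sites.

\begin{prop}\label{prop:action}
For every c.e.\ pattern $\mathcal E=\mathcal E_e$ and every $j\in J$, the $G$-set $X_j$ extends to a $\Delta$-set $\widehat X_j$ with finitely generated stabilizers and the following property. A point $z\in Z$ satisfies $zr\in Z$ if and only if $z=x_v$ for an edge $vv'$ of color $j$. In that case $zr=x_{v'}$.
\end{prop}

\begin{proof}
Let $\rho_i$ exchange the endpoints of each edge of the configuration graph with port $i$. This commutes with $P_i$. Indeed, the two homomorphisms at the ends of the edge agree on $P_i$, except for an edge leaving a converter. There we use $\lambda^2\psi^\lambda=\psi$ on $P_2$, from Lemma \ref{lem:speed}. The endpoints form finitely many $P_i$-orbits because $\psi$ is nonzero on $P_i$. Lemmas \ref{lem:glue} and \ref{lem:structure} give a $\Delta_0$-set $\widetilde X_j$ with finitely generated stabilizers.

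By Lemma \ref{lem:glue}(1), the $W$-orbit of a root meets $X_j$ exactly in the component of that root. The component is a tree, so the orbit is free. Hence we can let $r$ exchange $c_L\omega$ and $c_R\omega$ for all $\omega\in W$. A second application of Lemma \ref{lem:glue}, to
\[
Y_j=c_LW\cup c_RW,
\]
gives $\widehat X_j$. The last assertion follows from Lemma \ref{lem:root}.
\end{proof}

\subsection{Locality}
We now show that the action near a site of large index does not depend on the program $e$.

A \emph{germ} based at a vertex $v$ is a triple $(u,\alpha,\beta)$. Here $u$ is a state on the side of $v$, $\alpha$ lies in the multiplicative group generated by the bases, and $\beta\in\Q$ is such that $\alpha4^{k!}+\beta\in\Z$ for all large $k$. When $v$ has index $a$ in $\mathcal E_e$, the \emph{value} of the germ is $(u,\alpha4^{k!}+\beta)$ with $k=\kappa(e,a)$. The germ $(0,1,0)$ is again called the site of $v$. For a finite pattern $\cG$, let $Z(\cG)$ be the set of germs in state $0$ based at its vertices. Two distinct germs have distinct values once the indices are large.

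\begin{lem}\label{lem:local}
Given a finite pattern $\cG$, a germ $\zeta\in Z(\cG)$, a color $j$ and $g\in\Delta$, one can compute a number $a_0$ and either a germ $\zeta g\in Z(\cG)$ or the answer ``undefined'', so that the following holds.

Suppose that $\cG$ is a union of components of a c.e.\ pattern $\mathcal E_e$, with all its indices above $a_0$. Let $z$ be the value of $\zeta$. Then $zg\in\widehat X_j$ lies in $Z$ exactly when $\zeta g$ is defined, and it is then the value of $\zeta g$.

The computation uses only the edge of color $j$, if there is one, at the base of $\zeta$. The germ $\zeta g$ is based at the same vertex or at the other end of that edge.
\end{lem}

\begin{proof}
Modulo any integer, $4^{k!}$ is constant from a computable point on. So a reduced word of $\Delta_0$ can be followed inside $X_j$ from a germ either for all large $k$, ending at a computable germ, or for no large $k$.

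Next we decide whether the value of a germ $(u,\alpha,\beta)$ lies in the component of a root. All positions in these components are products of bases. If $\beta\ne0$, then $\alpha4^{k!}+\beta$ is not such a product for large $k$. Indeed, if $\alpha+\beta\neq0$, it tends to infinity while its valuation at each base prime stays bounded. If $\alpha+\beta=0$, it is divisible by a fixed prime that divides no base.

If $\beta=0$, the position is even, so it can lie in a root component only inside some $T_{v'}$. By \eqref{eq:trees}, the factorial belonging to $v'$ then differs from $k!$ by a bounded amount, so $v'=v$. Whether the value lies in $T_v$ depends only on $(u,\alpha)$. So does the word $\omega'\in W$ that leads to it from $x_v$.

Now write $g=g_0rg_1r\cdots rg_l$ in reduced form, with $g_i\in\Delta_0$. By Lemma \ref{lem:glue}, $zg$ can lie in $Z$ only if each $r$ is applied at a point of $Y_j$. Suppose that the point reached before some $r$ is $yh$, where $y$ is the value of a germ based at $v$ and $h\in\Delta_0$.

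Write $h=h'\omega$ with $\omega\in W$, where either $h'\in G$ or the reduced form of $h'$ ends in $\rho_ig'$ with $g'\in G\setminus P_i$. Then $h'$ followed by any reduced word of $W$ is reduced. Hence $yh\in Y_j$ exactly when $yh'$ lies in $X_j$ and in the component of a root. By the above, this is decidable. When it holds, $yh'=x_v\omega'$ and $v$ has an edge $vv'$ of color $j$, so
\[
yhr=x_{v'}\,\omega'\omega .
\]
We continue from the site of $v'$. After the last $r$ we follow the remaining reduced word of $\Delta_0$. All thresholds used are computable and independent of $e$.
\end{proof}

\section{A non-computable dimension in $\R^3$}\label{sec:three}

\begin{proof}[Proof of Theorem \ref{thm:three}]
We may assume $\varepsilon<1$. Take one color, and choose $d$ so that $\delta(\Delta)<2+\varepsilon$. Let $\mathcal A\subset\N$ be c.e.\ but not computable, and let the pattern join $(L,a)$ to $(R,a)$ for $a\in\mathcal A$.

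Fix a large $a_*\in\mathcal A$, and let $H'<\Delta$ be the stabilizer of the left site of index $a_*$. It is finitely generated by Proposition \ref{prop:action}. The numbers $4^{k!}$ are eventually constant modulo $\psi(P)$. So for $a>a_*$ we can compute $\tau_a\in P$ taking both sites of index $a_*$ to those of index $a$. The element $g_a=\tau_ar\tau_a^{-1}r$ is nontrivial, and
\begin{equation}\label{eq:member}
g_a\in H'\iff a\in\mathcal A .
\end{equation}

Since $\dH\Lambda(\Delta)<3$, there is an open ball $D^+$ disjoint from its images under $\Delta\setminus\{1\}$. Since $\bO_3$ is a lattice, it contains a conjugate $\sigma$ of $r$ that is the inversion in an arbitrarily small closed ball $D$ near the center of $D^+$. Put
\[
H=\langle H',\sigma\Delta\sigma\rangle,\qquad \phi_{g,h}=\sigma g\sigma h\quad(g,h\in\Delta\setminus\{1\}).
\]
The maps $\phi_{g,h}$ send $D^+$ to disjoint subsets of $D$, and
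\[
\sup_D|\phi_{g,h}'|\asymp(\operatorname{diam}D)^4e^{-\ell(g)-\ell(h)}.
\]
They therefore form a conformal iterated function system.

Let $K$ be the limit set of the subsystem with alphabet $I=(\Delta\setminus\{1\})\times(H'\setminus\{1\})$. Its pressure is finite for $t>\delta(\Delta)$, and by (K2) it tends to infinity as $t\downarrow\delta(\Delta)$. So it has a zero $s_0>\delta(\Delta)$, and $s_0=\dH K$ by Bowen's formula \cite[Theorem 4.2.13]{MU}. If $D$ is small, then $s_0<2+\varepsilon$.

Finite compositions $\phi$ from the subsystem are distinct elements of $H$ with $\sup_D|\phi'|\asymp e^{-\ell(\phi)}$. Hence $\delta(H)\ge s_0$. For the opposite bound put $K_1=\Lambda(H')\cup(H'\setminus\{1\})\overline K$. Then
\[
\overline K=\sigma\Lambda(\Delta)\cup\sigma(\Delta\setminus\{1\})\sigma K_1 .
\]
It follows that the closed set $K_1\cup\overline K$ is $H$-invariant, so it contains $\Lambda(H)$. Iterating the formula covers it by countably many M\"obius images of $K$ and $\Lambda(\Delta)$. By (K1), $\dH\Lambda(H)=\delta(H)=s_0$. Since $s_0>2$, the group $H$ is Zariski dense.

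Let $I_a=I\cup((\Delta\setminus\{1\})\times\{g_a\})$. If $a\in\mathcal A$, then $I_a=I$ by \eqref{eq:member}. Otherwise $I_a\supsetneq I$, and we claim that its pressure at $s_0$ is positive. If it were zero, the invariant Gibbs measure of $I_a$ at $s_0$ would give positive mass to $I^\N$. This is impossible, because that measure is ergodic and charges every cylinder \cite[Chapter 2]{MU}.

The dimension of an infinite system is the supremum of the dimensions of its finite subsystems \cite[Theorem 4.2.13]{MU}. Therefore $a\notin\mathcal A$ if and only if some finite subsystem of $I_a$ has dimension greater than $s_0$. The finite subsystems can be enumerated, and bounded distortion makes their dimensions computable. If $s_0$ were computable, the complement of $\mathcal A$ would be c.e. This is a contradiction.
\end{proof}

\section{Transfer matrices and pressure}\label{sec:pressure}

Fix $s>2$, $n>2s+3$ and a rational $t_0\in(2,s)$. Put $m=n-3$. By Lemma \ref{lem:thin} we can fix $d$ so that $\delta(\Delta)<t_0$ for every admissible $G$.

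\subsection{The ambient group}
We use an upper half-space model over $\R^n=\R^3\times\R^m$ in which $p_4$ is $\infty$ and $\bO_3$ preserves $(\R^3\times\{0\})\cup\{\infty\}$. Let $p$ be the primitive integer vector on the ray of $p_4$. For $\gamma\in\bO_n$ with $\gamma\infty\ne\infty$, let $w(\gamma)$ be the squared radius of its isometric sphere. After a dilation, $w(\gamma)=|\ip p{\gamma p}|^{-1}\le1$. We also write $w(\xi)=w(\gamma)$ for $\xi=\gamma\infty$. With $o=(0,1)$ we have the standard formulas
\begin{equation}\label{eq:mobius}
\begin{gathered}
|\gamma x-\gamma\infty|=\frac{w(\gamma)}{|x-\gamma^{-1}\infty|},\qquad
w(\gamma\gamma')=\frac{w(\gamma)w(\gamma')}{|\gamma^{-1}\infty-\gamma'\infty|^2},\\
e^{-\ell(\gamma)}\asymp\frac{w(\gamma)}{(1+|\gamma\infty|^2)(1+|\gamma^{-1}\infty|^2)} .
\end{gathered}
\end{equation}
For some $c>0$, the translations by $\{0\}\times c\Z^m$ belong to $\bO_n$.

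Put $w_0=w(r)$. Our colors are the points of $J=N\{1,\dots,L\}^m$, where $N\in c\Z$, $N\ge5$ and $L\ge2$. Since $m>2s$,
\[
\sum_{j\in J\setminus\{i\}}|i-j|^{-2s}\asymp N^{-2s}L^{m-2s}\qquad(i\in J).
\]
Choose $L=L(N)$ so that these sums lie between $3(4/w_0)^s$ and a constant independent of $N$. Then choose $\theta\in(0,1)$ small, $N$ large, and a rational $t_1\in(t_0,s)$ close to $s$. We obtain, for $t\in[t_1,s]$ and $i\in J$,
\begin{equation}\label{eq:choice}
\sum_{j\ne i}\Big(\frac{w_0}{4|i-j|^2}\Big)^t\ge2,\qquad
\theta\sum_{j\ne i}\Big(\frac{4w_0}{|i-j|^2}\Big)^t+\frac1\theta\Big(\frac{4w_0}{N^2}\Big)^t\le\frac18 .
\end{equation}
We carry out Section \ref{sec:machine} with this $J$. This fixes $G$ and $\Delta$.

\begin{lem}\label{lem:sparse}
There is a finite index subgroup $\Delta'<\Delta$ containing $r$ with the following property. Put $P'=P\cap\Delta'$. If $t\in[t_1,s]$, $i\ne j$, and $y$ is within distance $1$ of $\R^3\times\{i\}$, then
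\[
\sum_{\xi\in P'r\infty}\frac{w_0^t}{|y-(\xi,j)|^{2t}}\le2\Big(\frac{4w_0}{|i-j|^2}\Big)^t,\qquad
\sum_{\substack{\xi\in\Delta'\infty\setminus P'r\infty\\ \xi\ne\infty}}\frac{w(\xi)^t}{|y-(\xi,j)|^{2t}}\le\frac\theta{4\,\#J}.
\]
\end{lem}

\begin{proof}
Let $Q$ be a large factorial, and let $\Delta'$ consist of the elements that permute $\{p,rp\}$ modulo $Q$.

Among null vectors $v$ with $\ip pv=\ip p{rp}$, the corresponding point of $\R^3$ is an affine function of $v$. So if two such integer vectors are congruent modulo $Q$, their points differ by an element of $Q\mathcal L$. Here $\mathcal L\subset\R^3$ is a fixed lattice containing the translation vectors of $P$. In particular, the shortest translation in $P'$ tends to infinity with $Q$. In the first sum, all terms but the largest then have total $o(1)$, and the first estimate follows.

Let $g\in\Delta'\setminus P'$. We claim that either $g\infty\in P'r\infty$ or $w(g)\le2/Q$. The congruences give the second alternative unless $gp\equiv rp$ and $\ip p{gp}=\ip p{rp}$. In that case $g\infty-r\infty\in Q\mathcal L$. By (K2) both points are at bounded distance from the plane $\partial\Pi$. For large $Q$ their difference is therefore parallel to $\partial\Pi$, and so it is the vector of some $\tau\in P$. This $\tau$ fixes $rp$ modulo $Q$, so it lies in $P'$.

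By (K2), each nontrivial double coset of $P$ in $\Delta$ contains a $g$ with $g\infty$ and $g^{-1}\infty$ bounded. By \eqref{eq:mobius}, the sum of $w(\xi)^{t_0}$ over the $P$-orbits in $\Delta\infty\setminus\{\infty\}$ converges. The sum of $|y-(\xi,j)|^{-2t}$ over one $P$-orbit is uniformly bounded. Hence the second sum is bounded by a multiple of a tail of a convergent series.
\end{proof}

Let $\Delta_j$ and $r_j$ be the conjugates of $\Delta'$ and $r$ by the translation by $(0,j)$. Let $\Gamma<\bO_n$ be generated by the $\Delta_j$. Put $\Gamma_0=P'$. For $k\ge1$ let $\Gamma_k$ be the set of products $\gamma=g_1\cdots g_k$ of \emph{syllables} $g_l\in\Delta_{j_l}\setminus P'$ with $j_l\ne j_{l+1}$.

By induction from \eqref{eq:mobius}, $\gamma\infty$ is within distance $1$ of $g_1\infty\in\R^3\times\{j_1\}$. Likewise $\gamma^{-1}\infty$ is within distance $1$ of $g_k^{-1}\infty$. Hence $\Gamma$ is the amalgam of the $\Delta_j$ over $P'$. The height of $\gamma o$ is at most $w(\gamma)\le(N-1)^{-2(k-1)}$, so
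\begin{equation}\label{eq:long}
\ell(\gamma)\ge k-1\qquad(\gamma\in\Gamma_k).
\end{equation}

From now on $C$ denotes constants that may depend on $\Gamma$, but not on a pattern or on $t\in[t_0,s]$. Fix a large ball $B_0\subset\R^n$ containing the unit balls around the points $r_j\infty$. By (K2) we can choose in each nontrivial coset $\gamma P'$ a \emph{normalized} element, with $\gamma^{-1}\infty\in B_0$.

Suppose that $\gamma\in\Gamma_k$, $\gamma'\in\Gamma_l$ and $\gamma\gamma'\in\Gamma_{k+l}$. Then
\begin{equation}\label{eq:cut}
\ell(\gamma\gamma')\ge\ell(\gamma)+\ell(\gamma')-C\qquad\text{if $\gamma^{-1}\infty\in B_0$ or $\gamma'\infty\in B_0$.}
\end{equation}
Indeed, one of the points $\gamma^{-1}o$ and $\gamma'o$ is bounded in the Euclidean metric. The other has height $1$ or is at Euclidean distance at least $1$ from it. So the geodesic between them passes near $o$.

Cutting at normalized prefixes gives $\sum_{\Gamma_k}e^{-t_0\ell(\gamma)}\le C^k$ for $k\ge1$. Hence
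\begin{equation}\label{eq:tail}
\sum_{\gamma\in\Gamma_k,\ \ell(\gamma)\ge R}e^{-t\ell(\gamma)}\le C^ke^{-(t-t_0)R}.
\end{equation}
Membership in $\Delta$ is decidable by means of its finite-sided Dirichlet domain. By \eqref{eq:long} and \eqref{eq:cut} we can therefore list the $\gamma\in\Gamma$ with $\ell(\gamma)\le R$.

A syllable is \emph{strong} if it lies in some $P'r_jP'$, and \emph{weak} otherwise. An element of $\Gamma$ is \emph{weak} if it has no strong syllable.

\subsection{The matrices}
Let $\mathcal E$ be a c.e.\ pattern. Regard $\widehat X_j$ as a $\Delta_j$-set, and glue these sets along $Z$, which has finitely many $P'$-orbits. Lemma \ref{lem:glue} gives a $\Gamma$-set with \emph{finitely generated stabilizers}.

For $z\in Z$ we say that $z\gamma$ is \emph{defined} if it lies in $Z$. By Lemma \ref{lem:glue}(1), every prefix of $\gamma$ is then defined at $z$. By Proposition \ref{prop:action}, each strong syllable crosses an edge of the pattern, from one site to the other.

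If $\cG$ is a finite pattern, Lemma \ref{lem:local} defines $\zeta\gamma$ for $\zeta\in Z(\cG)$, one syllable at a time. This partial action has the same properties, as one sees by placing $\cG$ at large indices. On $Z$ or on $Z(\cG)$ we define
\[
A_{k,t}(z,z')=\sum_{\gamma\in\Gamma_k:\ z\gamma=z'}e^{-t\ell(\gamma)},\qquad k\ge1 .
\]
These matrices are symmetric and nonnegative. We write $\|\cdot\|$ for the norm on $\ell^2$ and $\|\cdot\|_\infty$ for the supremum of the row sums. We omit $t$ when it is fixed.

\begin{lem}\label{lem:mult}
There is an integer $C_1$, independent of the pattern and of $t\in[t_1,s]$, such that entrywise
\begin{equation}\label{eq:mult}
A_{k+l}\le C_1A_kA_l,\qquad A_kA_l\le C_1A_{k+l+1}.
\end{equation}
For a finite pattern the pressure $\mathcal P(\cG,t)=\lim_k\frac1k\log\|A_k\|$ exists, and
\begin{equation}\label{eq:uniform}
C_1^{-1}e^{k\mathcal P}\le\|A_k\|\le C_1e^{(k+1)\mathcal P}.
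\end{equation}
Moreover, $\mathcal P(\cG,t')\ge\mathcal P(\cG,t)+t-t'$ for $t'<t$.
\end{lem}

\begin{proof}
The first inequality in \eqref{eq:mult} follows from \eqref{eq:cut}. For the second, choose $u_j\in\Delta_j\setminus P'$ in the $j$-th copy of $\ker\psi$. It fixes every point of $Z$ and of $Z(\cG)$. Send $(\gamma,\gamma')$ to $\gamma u_j\gamma'$, where $j$ differs from the last color of $\gamma$ and the first color of $\gamma'$. This map is injective because $P'\cap u_jP'u_j^{-1}=\{1\}$, and $\ell(\gamma u_j\gamma')\le\ell(\gamma)+\ell(\gamma')+C$.

Submultiplicativity gives the limit and the lower bound in \eqref{eq:uniform}. By symmetry,
\[
\|A_k\|^l=\|A_k^l\|\le C_1^{l-1}\|A_{l(k+1)-1}\|,
\]
which gives the upper bound. The last assertion follows from \eqref{eq:long}.
\end{proof}

\begin{lem}\label{lem:ends}
Let $t\in[t_1,s]$ and let $\cG$ be a nonempty finite pattern.
\begin{enumerate}
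\item The sum of $e^{-t\ell(\gamma)}$ over the weak $\gamma\in\Gamma_k$ is at most $C2^{-k}$, for all $k\ge0$.
\item If $\cG$ is a forest, then $\mathcal P(\cG,t)\le-\log2$.
\item If every vertex has an edge of every color, then $\mathcal P(\cG,t)\ge\log2$.
\end{enumerate}
\end{lem}

\begin{proof}
The sum over $P'$ converges. For $\gamma=g_1\cdots g_k$, the sum over $\gamma P'$ is at most
\[
Cw(\gamma)^t(1+|g_1\infty|^2)^{-t}
\]
by \eqref{eq:mobius}. These quantities have a finite sum over $\Gamma_1/P'$. Appending a syllable $g$ multiplies the quantity by $w(g)^t|\gamma^{-1}\infty-g\infty|^{-2t}$. By Lemma \ref{lem:sparse}, the sum of these factors over all weak cosets $gP'$ is at most $\theta/4$. This proves (1).

For (2), choose a root in each tree. Put $f(\zeta)=\theta^i$, where $i$ is the distance from the base of $\zeta$ to its root. A syllable multiplies $f$ by at most $\theta^{-1}$. A strong syllable multiplies it by $\theta$, except for at most one color. By Lemma \ref{lem:sparse} and \eqref{eq:choice}, the factors weighted by the change in $f$ have sum at most $\frac14+\frac14$. Hence $A_kf\le C2^{-k}f$, and Schur's test gives $\|A_k\|\le C2^{-k}$.

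For (3), every $\gamma=r_{j_1}\cdots r_{j_k}\in\Gamma_k$ permutes the sites. By \eqref{eq:mobius},
\[
e^{-\ell(\gamma)}\ge C^{-1}\prod_{l<k}\frac{w_0}{4|j_l-j_{l+1}|^2}.
\]
Testing $A_k$ on the indicator of the sites and using \eqref{eq:choice} gives $\|A_k\|\ge C^{-1}2^k$.
\end{proof}

\subsection{Two-sided certificates}

\begin{prop}\label{prop:cert}
Given rationals $t_1\le t'<t\le s$, one can compute a finite pattern $\cG$ together with
\begin{enumerate}
\item[(U)] an integer $k(\cG)$ such that $\|A_{k(\cG),t}\|_\infty\le1/(2C_1)$;
\item[(L)] a germ $\zeta$, an integer $k$ and a finite set $F\subset\Gamma_k$ fixing $\zeta$, such that $\sum_{\gamma\in F}e^{-t'\ell(\gamma)}>C_1$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1. There is a pattern with $\mathcal P(\cG,t)<0<\mathcal P(\cG,t')$.}
Choose $k$ with $\log(2C_1^2)<(k+1)(t-t')$, and put $M=64(\#J)^{k+2}$. We claim that from any pattern with more than $M$ vertices we can delete a vertex so that $\|A_{k,t}\|$ is at least half its former value.

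Take a unit vector $f\ge0$ with $(A_kf,f)\ge\frac34\|A_k\|$. Let $f_v$ be its restriction to the germs based within distance $k+1$ of $v$. A ball of this radius has at most $(\#J)^{k+2}$ vertices, so $\|f_v\|\le1/8$ for some $v$. By Lemma \ref{lem:local}, deleting $v$ does not change the rows of $A_k$ on the support of $f-f_v$. The new norm is therefore at least
\[
(A_k(f-f_v),f-f_v)\ge\tfrac34\|A_k\|-2\|A_k\|\,\|f_v\|\ge\tfrac12\|A_k\| .
\]

The free product of $\#J$ groups of order two is residually finite. So some finite quotient has a bipartite Cayley graph of girth greater than $M$. This is a pattern, and its pressure is positive by Lemma \ref{lem:ends}(3). Delete vertices as in the claim until $M$ remain. The result is a forest, whose pressure is negative by Lemma \ref{lem:ends}(2).

Let $\cG$ be the first pattern in this sequence with negative pressure at $t$. By \eqref{eq:uniform}, its predecessor has $\|A_k\|\ge C_1^{-1}$. Using \eqref{eq:uniform} again, we get
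\[
\mathcal P(\cG,t)\ge-\frac{\log(2C_1^2)}{k+1}>t'-t .
\]
Lemma \ref{lem:mult} now gives $\mathcal P(\cG,t')>0$.

\emph{Step 2. The certificates exist.}
An element with a strong syllable can be written as $\gamma'\gamma''\gamma'''$, where $\gamma'$ and $\gamma'''$ are weak and $\gamma''$ begins with some $r_i$ and ends with some $r_j$. By \eqref{eq:cut}, lengths are additive here up to a constant. Wherever the element is defined, $\gamma''$ leads from a site to a site. Lemma \ref{lem:ends}(1) gives
\[
\|A_{k,t}\|_\infty\le C2^{-k}+C(\#\cG)^2\sum_{\substack{k'+k''+k'''=k\\ k''\ge1}}2^{-k'-k'''}\|A_{k'',t}\| .
\]
This tends to $0$ because $\mathcal P(\cG,t)<0$, which gives (U).

At the parameter $t'$ we have $\|A_k\|>2C_1$ for some $k$. By the spectral theorem, some $\zeta$ satisfies $A_k^l(\zeta,\zeta)>(2C_1)^l$ for infinitely many $l$. By \eqref{eq:mult}, the entries $A_{l(k+1)-1}(\zeta,\zeta)$ are unbounded, which gives (L).

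\emph{Step 3. The certificates can be found.}
Condition (L) can be verified by Lemma \ref{lem:local}. To verify (U), split each row sum into three parts. The weak elements are bounded by Lemma \ref{lem:ends}(1), and the elements of length at least $R$ by \eqref{eq:tail}. The remaining elements are finite in number. By \eqref{eq:cut}, they are defined only at germs obtained from a site by an element of length at most $R+C$. These germs can be listed.

We thus compute upper bounds for $\|A_{k,t}\|_\infty$. For the pattern of Step 1 they fall below $1/(2C_1)$ when $k$ and then $R$ are large. A search over all finite patterns and all these data therefore terminates.
\end{proof}

\section{Prescribing the Hausdorff dimension}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly (3) implies (2), and (2) implies (1) by Lemma \ref{lem:nec}. Assume (1), and keep the notation of Section \ref{sec:pressure}. Choose a computable sequence of rationals $t_1<q_0<q_1<\cdots$ tending to $s$. For $i\ge1$ let $\cG_i$ be the pattern given by Proposition \ref{prop:cert} for $(t',t)=(q_{i-1},q_i)$.

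\emph{The pattern.}
We place $\cG_1,\cG_2,\dots$ successively on disjoint sets of large indices. The placement will be computable, so their union is a c.e.\ pattern $\mathcal E_e$. There is no circularity, because the thresholds in Lemma \ref{lem:local} do not depend on $e$.

Let $A^{(i)}_k$ be the part of the matrix $A_{k,s}$ on $Z$ in which all strong syllables cross edges of $\cG_1,\dots,\cG_i$. These matrices satisfy the first inequality in \eqref{eq:mult}. We will compute integers $k_i$ such that
\begin{equation}\label{eq:induct}
\|A^{(i)}_{k_i}\|_\infty\le\frac1{2C_1}.
\end{equation}
By \eqref{eq:mult}, a bound of this form at $k$ gives the bound $2^{-l}/C_1$ at $lk$. Together with \eqref{eq:tail}, it yields an integer $S_i$, computable from $k_i$, with
\[
\sum_{k\ge1}\|A^{(i)}_k\|_\infty\le S_i .
\]

Lemma \ref{lem:ends}(1) provides $k_0$. For $i\ge1$ put $k_i=3k_{i-1}k(\cG_i)$. Choose $R_i$ so that the right side of \eqref{eq:tail}, with $k=k_i$ and $t=t_1$, is at most $1/(8C_1)$. Put $L_i=i(i+\log S_i)$. Let $Z_0$ be a fixed finite set of representatives of the $P'$-orbits in $Z$. By Lemma \ref{lem:local} we can place $\cG_i$ at indices so large that the following hold.
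\begin{enumerate}
\item[(a)] The partial actions on $Z$ and $Z(\cG_i)$ agree for elements of length at most $R_i+C$. This holds at the sites of $\cG_i$ and at their images under such elements.
\item[(b)] The set $F$ in certificate (L) fixes the value $z_i\in Z$ of its germ.
\item[(c)] No element of length at most $L_i+C$ takes a site of $\cG_i$ into $Z_0$.
\end{enumerate}
For (c) we use that the position of a germ tends to infinity with the index.

To check \eqref{eq:induct}, split a row sum into three parts. Elements whose strong syllables avoid $\cG_i$ contribute at most $1/(8C_1)$, by induction. Those of length at least $R_i$ contribute at most $1/(8C_1)$. Each remaining element has a prefix of length at most $R_i+C$ that leads to a site of $\cG_i$. By (a), these elements are all counted in one row of the matrix for $Z(\cG_i)$. By (U) they contribute at most $1/(8C_1)$. This proves \eqref{eq:induct}.

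\emph{The group and the lower bound.}
Some $z_0\in Z_0$ has infinitely many of the points $z_i$ in its $P'$-orbit. Let $H<\Gamma$ be the stabilizer of $z_0$. It is finitely generated.

By (b) and the second inequality in \eqref{eq:mult}, $A_{k,q_{i-1}}(z_i,z_i)\ge C_1$ for infinitely many $k$. So the stabilizer of $z_i$ has exponent at least $q_{i-1}$. Infinitely many of these stabilizers are conjugate to $H$, and hence
\[
\delta(H)\ge s .
\]

\emph{The upper bound.}
Let $\Sigma$ be the set of all $\gamma\in\Gamma$ for which $z_0\gamma$ is defined. Suppose that a strong syllable of $\gamma\in\Sigma$ crosses an edge of $\cG_i$. Then $\ell(\gamma)\ge L_i$, by (c) and \eqref{eq:cut}. Grouping the elements by the largest such $i$, we get for every $t>s$
\begin{equation}\label{eq:sum}
\sum_{\gamma\in\Sigma}e^{-t\ell(\gamma)}\le C+\sum_{i\ge1}S_ie^{-(t-s)L_i}<\infty .
\end{equation}

Let $\xi=\lim_l\gamma_lo\in\Lambda(H)$ with $\gamma_l\in H$. We pass to successive subsequences, trying to make the normalized prefix of $\gamma_l$ with $k$ syllables equal to a fixed element $\gamma^{(k)}$, for $k=1,2,\dots$. All these prefixes belong to $\Sigma$.

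Suppose that this succeeds for every $k$. By \eqref{eq:cut}, the ray from $o$ to $\xi$ passes within a fixed distance of every $\gamma^{(k)}o$. Thus $\xi$ lies in infinitely many shadows of balls of a fixed radius around points $\gamma o$ with $\gamma\in\Sigma$. These shadows have spherical diameter at most $Ce^{-\ell(\gamma)}$. By \eqref{eq:sum}, the set of such $\xi$ has dimension at most $s$.

Otherwise the process stops at some $\gamma^{(k)}$, where we allow $\gamma^{(0)}=1$. Write $\gamma_l=\gamma^{(k)}\gamma_l'$. Along a subsequence, either $\gamma'_l\in P'$, or the normalized first syllables $g_l$ of $\gamma_l'$ are distinct elements of one $\Delta_j$. In the first case $\gamma_l'o\to\infty$. In the second, \eqref{eq:cut} shows that $\gamma'_lo$ and $g_lo$ have the same limit. In both cases $\xi\in\Gamma\Lambda(\Delta_j)$ for some $j$. By (K2) this set has dimension $\delta(\Delta)<s$.

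We conclude from (K1) that
\[
s\le\delta(H)\le\dH\Lambda(H)\le s .
\]

\emph{Zariski density.}
The stabilizer of every point of $Z$ contains each copy of $\ker\psi\cap\Delta'$. Hence $\Lambda(H)$ contains $\gamma(\partial\Pi\times\{j\})$ for all $\gamma\in\Sigma$ and $j\in J$. Since $\delta(H)>t_1$, Lemma \ref{lem:ends}(1) shows that some element of $H$ has a strong syllable. So there are $\gamma$ and $i$ with $\gamma,\gamma r_i\in\Sigma$. The planes $\partial\Pi\times\{j\}$ span the hyperplane $\partial\Pi\times\R^m$, which does not contain the sphere $r_i(\partial\Pi\times\{i\})$. Thus $\Lambda(H)$ lies in no hypersphere, and $H$ is Zariski dense.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agol} I. Agol, \emph{Criteria for virtual fibering}, J. Topol. 1 (2008), 269--284.

\bibitem{Bass} H. Bass, \emph{Covering theory for graphs of groups}, J. Pure Appl. Algebra 89 (1993), 3--47.

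\bibitem{BJ} C. J. Bishop and P. W. Jones, \emph{Hausdorff dimension and Kleinian groups}, Acta Math. 179 (1997), 1--39.

\bibitem{BO} C. Bodart and D. Osin, \emph{Finitely presented groups with transcendental spectral radius}, arXiv:2404.17840.

\bibitem{Bow} B. H. Bowditch, \emph{Geometrical finiteness for hyperbolic groups}, J. Funct. Anal. 113 (1993), 245--317.

\bibitem{BCLU} J. Brown, V. Chousionis, D. Leykekhman and M. Urba\'nski, \emph{Rigorous Hausdorff dimension estimates for continued fractions in $\R^d$ and applications to dimension spectra}, arXiv:2612.22903.

\bibitem{CLUW} V. Chousionis, D. Leykekhman, M. Urba\'nski and E. Wendt, \emph{Rigorous Hausdorff dimension estimates for conformal fractals}, arXiv:2408.06330.

\bibitem{Con} J. H. Conway, \emph{Unpredictable iterations}, Proc. Number Theory Conf. (Boulder, 1972), 49--52.

\bibitem{CLWY} R. Coulon, M. Louvaris, D. T. Wise and G. Yehuda, \emph{On the growth spectrum of hyperbolic groups}, arXiv:2607.02147.

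\bibitem{FN} R. S. Falk and R. D. Nussbaum, \emph{A new approach to numerical computation of Hausdorff dimension of iterated function systems: applications to complex continued fractions}, Integral Equations Operator Theory 90 (2018), Paper No. 61.

\bibitem{Hig} G. Higman, \emph{Subgroups of finitely presented groups}, Proc. Roy. Soc. London Ser. A 262 (1961), 455--475.

\bibitem{HM} M. Hochman and T. Meyerovitch, \emph{A characterization of the entropies of multidimensional shifts of finite type}, Ann. of Math. 171 (2010), 2011--2038.

\bibitem{KZ} M. Kesseb\"ohmer and S. Zhu, \emph{Dimension sets for infinite IFSs: the Texan conjecture}, J. Number Theory 116 (2006), 230--246.

\bibitem{MU} R. D. Mauldin and M. Urba\'nski, \emph{Graph directed Markov systems}, Cambridge University Press, 2003.

\bibitem{McM} C. T. McMullen, \emph{Hausdorff dimension and conformal dynamics. III. Computation of dimension}, Amer. J. Math. 120 (1998), 691--721.

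\bibitem{Min} M. L. Minsky, \emph{Computation: finite and infinite machines}, Prentice-Hall, 1967.

\bibitem{RW} J. H. Rubinstein and S. Wang, \emph{$\pi_1$-injective surfaces in graph manifolds}, Comment. Math. Helv. 73 (1998), 499--515.

\bibitem{S79} D. Sullivan, \emph{The density at infinity of a discrete group of hyperbolic motions}, Publ. Math. IH\'ES 50 (1979), 171--202.

\bibitem{S84} D. Sullivan, \emph{Entropy, Hausdorff measures old and new, and limit sets of geometrically finite Kleinian groups}, Acta Math. 153 (1984), 259--277.

\bibitem{S87} D. Sullivan, \emph{Related aspects of positivity in Riemannian geometry}, J. Differential Geom. 25 (1987), 327--351.

\bibitem{Sun} H. Sun, \emph{NonLERFness of arithmetic hyperbolic manifold groups and mixed 3-manifold groups}, arXiv:1608.04816.

\bibitem{Vin} E. B. Vinberg, \emph{Hyperbolic reflection groups}, Russian Math. Surveys 40 (1985), no. 1, 31--75.

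\bibitem{VW} P. L. Vytnova and C. L. Wormell, \emph{Hausdorff dimension of the Apollonian gasket}, Invent. Math. 239 (2025), 909--946.

\end{thebibliography}

\end{document}
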